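\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\UA}{\mathsf{UA}}
\newcommand{\HOD}{\mathsf{HOD}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cp}{\mathrm{crit}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rest}{\restriction}
\newcommand{\bd}{\boldsymbol{\delta}}

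\begin{document}

\title{$\AD^+$ implies that every measure has finitely many generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a measure we mean an ultrafilter on an ordinal below $\Theta$. An ordinal $a$
in the ultrapower by a measure $U$ is a generator of $U$ if it is not of the form
$j_U(f)(s)$ for a finite sequence $s$ of ordinals below $a$. We prove from $\AD^+$
that (1) every measure has finitely many generators (see Theorem~\ref{main theorem}),
(2) a measure with $n$ generators has at most $2^n$ Rudin--Keisler predecessors up to
isomorphism (see Theorem~\ref{rk theorem}), and (3) for $\lambda<\Theta$, every subset
of $\lambda^\omega$ is $\sigma$-discrete or contains a Cantor set (see
Theorem~\ref{psp theorem}).

The tool is the normal iteration tree leading from a countable mouse to its direct
limit, from which we extract clubs of critical points at many ordinals simultaneously
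(see Lemma~\ref{tree lemma}). We also verify that the bound in (2) is attained, and that
finiteness fails both for ultrafilters on $[\omega_1]^\omega$ and inside $\HOD$ (see
Section~\ref{optimal}).
\end{abstract}

\maketitle

\section{Introduction}

Kunen proved that under $\AD$ every nonprincipal ultrafilter on $\omega_1$ is isomorphic
to a finite power of the club filter. His analysis of measures was continued by Jackson
through the projective ordinals and some distance beyond, and in that range every measure
receives an explicit finite description \cite{Jackson}. The analysis is an induction on
Suslin cardinals, and it has not been carried out all the way to $\Theta$. Much less is
known about an arbitrary measure below $\Theta$. It is ordinal definable, by another
theorem of Kunen, and Goldberg \cite{UAAD} recently showed that under $\AD^+$ any two such
measures are comparable in the Ketonen order, that is, the Ultrapower Axiom ($\UA$) holds
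below $\Theta$.

The most basic feature of the known cases is their finiteness, and in $\ZFC$ there is a
corresponding problem: can a countably complete ultrafilter have infinitely many
predecessors? For the Rudin--Frol\'ik order, Gitik showed that this is consistent and
Goldberg showed that it contradicts $\UA$; see \cite{RF} for the history. For the
Rudin--Keisler order, it happens whenever some $\kappa$ is $(\kappa+2)$-strong, with or
without $\UA$. In particular it happens in $\HOD^{L(\bR)}$. So the two available guides to
measures under determinacy, the Kunen--Jackson analysis and the structure of $\HOD$,
suggest opposite answers.

We settle the finiteness problem under $\AD^+$, for all measures below $\Theta$ and for
both orders.\footnote{We have not seen the determinacy form of the problem stated in
print. The questions discussed in \cite{RF} are posed in $\ZFC$.} Call an ultrafilter on
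an ordinal below $\Theta$ a \emph{measure}. An ordinal $a$ in the ultrapower by a measure
$U$ is a \emph{generator} of $U$ if there are no function $f$ and finite sequence $s$ of
ordinals below $a$ such that $a=j_U(f)(s)$.

\begin{theorem}\label{Main}
Assume $\AD^+$. Then every measure has finitely many generators.
\end{theorem}

This gives a normal form which generalizes Kunen's theorem on $\omega_1$. Say that an
ultrafilter $W$ on increasing $n$-tuples of ordinals is \emph{normal in each coordinate}
if for all $k<n$, every ordinal-valued function $f$ such that $f(s)<s(k)$ almost
everywhere is almost everywhere a function of $s\rest k$.

\begin{corollary}\label{normal form}
Assume $\AD^+$. Then every measure is isomorphic to an ultrafilter on increasing
$n$-tuples, for some $n<\omega$, which is normal in each coordinate.
\end{corollary}

Recall that $W\leq_{RK}U$ if $W=f_*U=\{A: f^{-1}[A]\in U\}$ for some function $f$, and
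that $W$ is \emph{isomorphic} to $U$ if $f$ can be taken injective on a set in $U$. We
write $\dim(U)$ for the number of generators of $U$.

\begin{theorem}\label{RK}
Assume $\AD^+$, and let $U$ be a measure. Then up to isomorphism $U$ has at most
$2^{\dim(U)}$ Rudin--Keisler predecessors, counting $U$ itself. If $W\leq_{RK}U$ is a
measure not isomorphic to $U$, then $\dim(W)<\dim(U)$.
\end{theorem}

Rudin--Frol\'ik predecessors are Rudin--Keisler predecessors, so there are finitely many
of those too. Another consequence is that moving to larger ordinals produces no new
ultrapowers of small ones.

\begin{corollary}\label{local}
Assume $\AD^+$, and let $U$ be a measure.
\begin{enumerate}
\item For every infinite $\rho<\Theta$ there is a measure $W$ on $\rho$ such that
$j_U\rest(\rho+1)=j_W\rest(\rho+1)$.
\item $j_U$ is discontinuous at no more than $\dim(U)$ regular cardinals below $\Theta$.
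\end{enumerate}
\end{corollary}
\noindent
Hence every bound on the ultrapowers of $\rho$ by measures on $\rho$ holds for all
measures. For instance, Jackson's bound $j_U(\bd^1_{2n+1})<\bd^1_{2n+3}$ \cite{Jackson}
is valid for every measure $U$ on every ordinal below $\Theta$.

Theorem~\ref{Main} also has a topological form. Give $\lambda^\omega$ the product of the
discrete topologies, and call a space \emph{$\sigma$-discrete} if it is a countable union
of discrete subspaces. In $\ZFC$, a subset of $\lambda^\omega$ which is Borel (Stone
\cite{Stone}) or analytic (El'kin \cite{Elkin}) is $\sigma$-discrete or contains a Cantor
set. We obtain this dichotomy for all sets.

\begin{theorem}\label{PSP}
Assume $\AD^+$, and let $\lambda<\Theta$. Then every subset of $\lambda^\omega$ either is
$\sigma$-discrete or contains a homeomorphic copy of $2^\omega$.
\end{theorem}

We take our setting from the proof by Blue and Sargsyan \cite{BS} that $\omega_1$ and the
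other regular Suslin cardinals are $\Theta$-Berkeley. They place a given wellorderable
structure inside the direct limit of a countable mouse and use full normalization to
treat the iterations leading to that limit as normal trees. The iteration points then
become a club, or an $\omega$-club, of critical points of elementary embeddings.
Lemma~\ref{tree lemma}(2) resembles this last step, but they
need one such club, at a cardinal which is regular in $V$. The ordinals that arise from
the generators of a measure may well be singular in $V$, and they vary with the point of
the measure space. We therefore work in the $\ZFC$ model constructed from the tree itself,
and obtain clubs of critical points at all of its regular cardinals at once.

\subsection{Attributions}
Clause (1) of Lemma~\ref{tree lemma} is a uniform version of the counting behind the
Steel--Woodin theorem that there is no $\kappa^+$-sequence of distinct subsets of
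$\kappa$. Clause (2) is proved by the pressing down argument from the comparison lemma,
and is close to Steel's proof that regular cardinals are measurable
\cite[Chapter~8]{OIMT}. Normal trees leading to direct limits are applied to measures, for
other purposes, in \cite{JSS} and \cite{GSS}. Lemma~\ref{hull lemma} is in the spirit of
the standard theory of generators, and the passage from measures to $\sigma$-ideals in
Section~\ref{psp section} is Kunen's. We do not use $\UA$.

\section{Preliminaries}

\subsection{Determinacy}
Our background theory is $\ZF+\AD^+$, which includes $\DC_\bR$. We use the following
facts; see \cite{Jackson}, \cite{KW} and \cite{Larson}.
\begin{itemize}
\item[(D1)] (Moschovakis' Coding Lemma) If $\leq$ is a prewellordering of $\bR$ of length
$\lambda$ and $n<\omega$, then for every subset of $\lambda^n$, the set of its codes is
projective in $\leq$, at a fixed level. In particular, $\wp(\lambda^n)$ is a surjective
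image of $\bR$, so countable and dependent choices of subsets of $\lambda^n$ are available.
\item[(D2)] Every ultrafilter is countably complete. (Kunen) Every countably complete
filter on an ordinal below $\Theta$ extends to an ultrafilter.
\item[(D3)] (Woodin) Every true $\Sigma^2_1$ sentence has a $\Delta^2_1$ witness.
Moreover $\bd^2_1$, the supremum of the lengths of the $\boldsymbol{\Delta}^2_1$
prewellorderings, is a limit of Suslin cardinals.
\item[(D4)] Every set of reals has the Baire property, and wellordered unions of meager
sets are meager.
\item[(D5)] (Woodin; see \cite{CK}) For $\lambda<\Theta$, a subset of $\lambda^\omega$
either is wellorderable or admits an injection from $2^\omega$.
\end{itemize}

\subsection{Inner model theory}
Premice are as in \cite{OIMT}, except that, as in \cite{BS}, they may be built over a
real and relative to a fixed iteration strategy $\Psi$. They have no extenders of
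superstrong type. The only substantial input from inner model theory is the following
combination of the $\HOD$ analysis with full normalization.

\begin{theorem}[Steel--Woodin; Schlutzenberg, Siskind--Steel]\label{capture}
Assume $\AD^+$. Let $\lambda<\bd^2_1$ and $S\subseteq\lambda\times\lambda$. Then there are
a countable premouse $\Pm\vDash\ZFC$ and a normal iteration tree $\T$ on $\Pm$, whose main
branch does not drop, such that $\lambda$ and $S$ belong to the last model of $\T$.
\end{theorem}

Here is where to find this. By \cite[Theorems~4.3 and~4.7]{BS}, applied as at the start of
the proof of \cite[Theorem~7.1]{BS}, there is a coarse tuple absorbing $\lambda$. It
provides a model $L^\Psi_\alpha(\bR)$ and pairs $(\Pm_x,\Sigma_x)$ such that the direct
limit $\M_\infty(\Pm_x,\Sigma_x)$ agrees with the $\HOD_{\Psi,x}$ of that model up to its
$\Theta$, which exceeds $\lambda$ (compare \cite{SW}). By the Coding Lemma, $S$ is ordinal
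definable in that model from $\Psi$ and a real, so $S\in\M_\infty(\Pm_x,\Sigma_x)$ for a
cone of $x$. By full normalization, this direct limit is the last model of a single normal
tree on $\Pm_x$; see \cite{Sch}, \cite{SS} and \cite{MPSC}. This is the tree denoted by
$\T_{\Pm,\M_\infty(\Pm,\Sigma)}$ in \cite[Sections~6 and~7]{BS}.

Given a normal tree $\T$, we write $\M_\xi$, $E_\xi$ and $i_{\xi,\eta}$ for its models,
extenders and embeddings. We need only these standard properties \cite{OIMT}.
\begin{itemize}
\item[(T1)] The lengths $\lh(E_\xi)$ are strictly increasing. If $\xi<\eta$, then $\M_\xi$
and $\M_\eta$ agree below $\lh(E_\xi)$, and $\lh(E_\xi)$ is a cardinal of $\M_\eta$. Hence
by acceptability, $\wp(\gamma)\cap\M_\eta\subseteq\M_\xi|\lh(E_\xi)$ for all
$\gamma<\lh(E_\xi)$.
\item[(T2)] If $\eta$ is a limit node, then the branch $[0,\eta)_\T$ is closed and
unbounded in $\eta$, it drops finitely often, and $\M_\eta$ is the direct limit along it.
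\item[(T3)] The critical points of the extenders used along a branch are strictly
increasing.
\end{itemize}

\subsection{Measures and their generators}
Let $U$ be an ultrafilter on $\lambda<\Theta$. By (D1) and (D2), the classes $[g]$ modulo
$U$ of the functions $g:\lambda\to\lambda$ are wellordered. We identify them with the
elements of an ordinal $\Lambda_U$. For $\beta<\lambda$, $j(\beta)=j_U(\beta)$ is the class
of the constant function with value $\beta$. For $f:\lambda^n\to\lambda$, let
\[
j(f)([g_1],\dots,[g_n])=[\alpha\mapsto f(g_1(\alpha),\dots,g_n(\alpha))].
\]
For $X\subseteq\Lambda_U$, the \emph{hull} $H(X)$ consists of all $j(f)(s)$ with
$s\in X^{<\omega}$. We allow $n=0$, so every hull contains each $j(\beta)$. Composing
functions shows that $H(H(X))=H(X)$. For $a\in\Lambda_U$, put
\[
H_a=H(\{b:b<a\}),\qquad\text{and let}\qquad G_U=\{a\in\Lambda_U: a\notin H_a\}.
\]
Thus $G_U$ is the set of generators of $U$. No form of \L o\'s' Theorem is needed below.

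Since $[g]=j(g)([\id])$, every generator is at most $[\id]$. If $U$ is regarded as an
ultrafilter on a larger ordinal, then $\Lambda_U$ is end-extended and $G_U$ does not
change, as one sees by truncating functions. So we may always take $\lambda$ to be as large
as is convenient.

\begin{lemma}\label{hull lemma}
Suppose $K\subseteq\Lambda_U$ and $H(K)=K$. Then every $b\in K$ belongs to
$H(K\cap G_U\cap(b+1))$. In particular, $K=H(K\cap G_U)$.
\end{lemma}
\begin{proof}
The proof is by induction on $b$. There is nothing to do if $b\in G_U$, so suppose that
$b=j(f)(s_1,\dots,s_n)$ with each $s_i<b$. For $\beta$ in the range of $f$, consider the
tuples in $f^{-1}\{\beta\}$ whose maximum is as small as possible, and let
$(t_1(\beta),\dots,t_n(\beta))$ be the lexicographically least of them. Let $t_i(\beta)=0$
for other $\beta$. Set $b_i=j(t_i)(b)$. Then $b_i\in K$,
$b_i\leq\max(s_1,\dots,s_n)<b$, and $b=j(f)(b_1,\dots,b_n)$. Now apply the induction
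hypothesis to $b_1,\dots,b_n$.
\end{proof}

\section{Clubs of critical points and ladder systems}

\textbf{The main ideas.} Infinitely many generators would be represented by functions
$g_0<g_1<\cdots$, and these attach to almost every $\alpha$ a set
$z_\alpha=\{g_n(\alpha):n<\omega\}$ of order type $\omega$. We will show that no
wellorderable family of such sets is rich enough for this. Consider first
$\lambda=\omega_1$. The family then belongs to some $L[x]$, and $x^\#$ yields two things: a
uniform enumeration in order type $\gamma$ of the subsets of $\gamma$ in $L[x]$, and a club
of $L[x]$-regular cardinals, none of which is the supremum of any $z_\alpha$. For larger
$\lambda$ the sharp of the family is of no help, since its indiscernibles lie above
$\lambda$. The tree of Theorem~\ref{capture} takes its place, and yields both things at
every level below $\lambda$.

\begin{lemma}[$\ZFC$]\label{tree lemma}
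Let $\T$ be a normal iteration tree on a countable premouse, with last model $\M$.
\begin{enumerate}
\item For every infinite ordinal $\gamma\in\M$, $|\wp(\gamma)\cap\M|\leq|\gamma|$.
\item For every uncountable regular cardinal $\rho\in\M$, there is a club
$C\subseteq\rho$ such that each $\gamma\in C$ is the critical point of an extender used
in $\T$. Each $\gamma\in C$ is an uncountable regular cardinal of $\M$.
\end{enumerate}
\end{lemma}
\begin{proof}
An induction on $\xi$ shows that
\begin{equation}\label{size}
|\M_\xi|\leq|\xi|+\aleph_0 .
\end{equation}
Indeed, an element of $\M_{\xi+1}$ is determined by a finite subset of $\lh(E_\xi)$, a
term, and a parameter from an earlier model. At limits we use (T2).

For (1), let $\xi$ be least such that either $\xi$ is the last node or
$\lh(E_\xi)>\gamma$. By (T1), $\wp(\gamma)\cap\M\subseteq\M_\xi$. The map
$\zeta\mapsto\lh(E_\zeta)$ embeds $\xi$ into $\gamma+1$, so $|\M_\xi|\leq|\gamma|$ by
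\eqref{size}.

For (2), note that $|\M|\geq\rho$, so by \eqref{size}, $\rho$ is a node of $\T$. Let $b$
be the part of $[0,\rho)_\T$ beyond all drops in model or degree. It is a club in $\rho$.
For $\gamma\in b$, let $\kappa_\gamma$ be the critical point of the extender applied to
$\M_\gamma$ along $b$. By (T3), the $\kappa_\gamma$ are strictly increasing, and
$\kappa_\gamma=\cp(i_{\gamma,\gamma'})$ whenever $\gamma<\gamma'\in b$. By \eqref{size},
$\kappa_\gamma<\rho$. Let $D$ be the club of limit points $\gamma<\rho$ of $b$ such that
$\ot(b\cap\gamma)=\gamma$ and $\kappa_\eta<\gamma$ for all $\eta\in b\cap\gamma$. Then
$\kappa_\gamma\geq\gamma$ for all $\gamma\in D$.

\begin{claim}
The set $A=\{\gamma\in D:\kappa_\gamma>\gamma\}$ is nonstationary.
\end{claim}
\begin{proof}
Suppose $A$ is stationary. For each $\gamma\in A$ there are $\eta\in b\cap\gamma$ and
$\bar\kappa\in\M_\eta$ with $i_{\eta,\gamma}(\bar\kappa)=\kappa_\gamma$. By Fodor's Lemma
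and \eqref{size}, one pair $(\eta,\bar\kappa)$ works for all $\gamma$ in a stationary set
$A'\subseteq A$. Hence $i_{\gamma,\gamma'}(\kappa_\gamma)=\kappa_{\gamma'}$ for all
$\gamma<\gamma'$ in $A'$.

Let $\gamma'\in A'$ be a limit point of $A'$. The ordinal $\gamma'$ is below
$\kappa_{\gamma'}$, and $\M_{\gamma'}$ is a direct limit, so
$\gamma'=i_{\gamma,\gamma'}(\zeta)$ for some $\gamma\in A'\cap\gamma'$ and some
$\zeta<\kappa_\gamma$. As $\kappa_\gamma$ is the critical point of $i_{\gamma,\gamma'}$, we
get $\gamma'=\zeta<\kappa_\gamma$. This contradicts $\gamma'\in D$.
\end{proof}

Let $C\subseteq D\setminus A$ be a club, and let $\gamma\in C$. Then
$\gamma=\kappa_\gamma=\cp(E_\xi)$ for some $\xi$. So $\gamma$ is an uncountable regular
cardinal of $\M_\xi|\lh(E_\xi)$, and by (T1), this structure contains every subset of
$\gamma$ in $\M$.
\end{proof}

We now isolate the consequence of Lemma~\ref{tree lemma} that we need, in a form which
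does not mention mice and so can be reflected.

\begin{definition}\label{sparse}
A \textbf{ladder} on $\lambda$ is a set of ordinals of order type $\omega$ whose supremum
is less than $\lambda$. A \textbf{ladder system} on $\lambda$ is a set
$Z=\{z_\alpha:\alpha<\lambda\}$ of ladders on $\lambda$. We say $Z$ is \textbf{sparse} if
there are a function $e:Z\to\lambda$ and a sequence
$(C_\rho:\rho<\lambda\text{ a limit ordinal})$ such that
\begin{enumerate}
\item $e(z)<\sup z$ for all $z\in Z$, and the map $z\mapsto(\sup z,e(z))$ is injective,
\item each $C_\rho$ is closed and unbounded in $\rho$, and
\item for each $\rho$, either $\ot(C_\rho)<\rho$, or $\sup z\notin C_\rho$ for all
$z\in Z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{sparse theorem}
Assume $\AD^+$. Then every ladder system on an ordinal $\lambda<\Theta$ is sparse.
\end{theorem}
\begin{proof}
Suppose there is a counterexample. The assertion that some ladder system on $\lambda$ is
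not sparse quantifies only over ordinals below $\lambda$ and subsets of $\lambda^3$. By
(D1), if $\leq$ is a prewellordering of $\bR$ of length $\lambda$, then this assertion is
first order over $(V_{\omega+1},\in,\leq)$, uniformly in $\leq$. So the existence of a
counterexample is a $\Sigma^2_1$ sentence, and by (D3) there is a counterexample
$Z=\{z_\alpha:\alpha<\lambda\}$ with $\lambda<\bd^2_1$.

Apply Theorem~\ref{capture} to $S=\{(\alpha,\xi):\xi\in z_\alpha\}$, obtaining $\Pm$ and a
tree $\T$ with last model $\M$. Then $Z\in\M$ and $Z\subseteq\M$. The models of $\T$ are
uniformly wellordered, so there is a set of ordinals $B$ which codes $\T$, with its models
and embeddings, together with an enumeration of $\Pm$ in order type $\omega$. Let $N=L[B]$.
Then $N\vDash\ZFC$, and in $N$, $\T$ is a normal tree on a countable premouse. We construct
$e$ and $(C_\rho)$ inside $N$.

By Lemma~\ref{tree lemma}(1), for each limit $\gamma<\lambda$ the set
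$\{z\in Z:\sup z=\gamma\}$ has an injection into $\gamma$. Choose one for each $\gamma$,
and let $e$ be their union. Next choose $C_\rho$ for each limit $\rho<\lambda$ as follows.
\begin{itemize}
\item[(a)] If $\rho=\omega$, let $C_\rho=\omega$.
\item[(b)] If $\rho$ is singular in $N$, let $C_\rho$ be a club in $\rho$ of order type
less than $\rho$.
\item[(c)] If $\rho$ is uncountable and regular in $N$, let $C_\rho$ be given by
Lemma~\ref{tree lemma}(2).
\end{itemize}
For $z\in Z$, the ordinal $\sup z$ is infinite and has cofinality $\omega$ in $\M$. So in
cases (a) and (c), $\sup z\notin C_\rho$. Thus the three clauses of Definition~\ref{sparse}
hold in $N$. They are absolute, so $Z$ is sparse in $V$, a contradiction.
\end{proof}

\section{Every measure has finitely many generators}

\begin{theorem}\label{main theorem}
Assume $\AD^+$, and let $U$ be a measure. Then $G_U$ is finite.
\end{theorem}
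\begin{proof}
Let $U$ be an ultrafilter on $\lambda<\Theta$. Enlarging $\lambda$, we may assume that
$\lambda_0\in U$ for some $\lambda_0<\lambda$. Suppose $a_0<a_1<\cdots$ are generators, and
use (D1) to choose $g_n$ with $[g_n]=a_n$. Each $a_n$ is at most $[\id]$. So by countable
completeness there is $B\in U$ with $B\subseteq\lambda_0$ such that for all $\alpha\in B$,
\[
g_0(\alpha)<g_1(\alpha)<g_2(\alpha)<\cdots\leq\alpha .
\]
For $\alpha\in B$, set $z_\alpha=\{g_n(\alpha):n<\omega\}$ and
$\gamma(\alpha)=\sup z_\alpha$. Let $a=[\gamma]$. By countable completeness again,
$a=\sup_n a_n$. Therefore
\begin{equation}\label{union}
H_a=\bigcup_{n<\omega}H_{a_n}.
\end{equation}
The set $Z=\{z_\alpha:\alpha\in B\}$ is a ladder system on $\lambda$. By
Theorem~\ref{sparse theorem} it is sparse, as witnessed by some $e$ and $(C_\rho)$. We use
$e$ to show that $a$ is a generator, and then we use $(C_\rho)$ to show that it is not.

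\begin{claim}\label{not in}
$a\notin H_a$.
\end{claim}
\begin{proof}
Let $c=[\alpha\mapsto e(z_\alpha)]$, so that $c<a$. Let $f_n(\delta,\zeta)$ be the $n$th
element of the unique $z\in Z$ with $\sup z=\delta$ and $e(z)=\zeta$, and let it be $0$ if
there is no such $z$. Then for all $n$,
\[
a_n=j(f_n)(a,c).
\]
If $a\in H_a$, then by \eqref{union} both $a$ and $c$ belong to $H_{a_k}$ for some $k$. It
follows that $a_k\in H_{a_k}$, although $a_k$ is a generator.
\end{proof}

We have $j(\lambda_0)\in H_a$ and $j(\lambda_0)>[\id]\geq a$. So there is a least
$b\in H_a$ with $b\geq a$. By Claim~\ref{not in}, $b>a$. Thus
\begin{equation}\label{gap}
b\in H_a\qquad\text{and}\qquad H_a\cap[a,b)=\emptyset .
\end{equation}
Let $b=[r]$. Then $\gamma(\alpha)<r(\alpha)$ almost everywhere. Moreover $r(\alpha)$ is a
limit ordinal almost everywhere, since otherwise $\alpha\mapsto r(\alpha)-1$ would
represent an element of $H_a\cap[a,b)$. So we can define, for almost all $\alpha$,
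\[
m(\alpha)=\min\bigl(C_{r(\alpha)}\setminus\gamma(\alpha)\bigr).
\]
Then $a\leq[m]<b$. Hence the next claim contradicts \eqref{gap} and completes the proof.

\begin{claim}
$[m]\in H_a$.
\end{claim}
\begin{proof}
Because $b\in H_a$, it is enough to write $[m]=j(f)(b,[t])$ for some $f$ and some $t$ with
$[t]<a$. By clause (3) of Definition~\ref{sparse}, one of two cases holds.

Suppose first that $\ot(C_{r(\alpha)})<r(\alpha)$ almost everywhere. The ordinal
$[\alpha\mapsto\ot(C_{r(\alpha)})]$ belongs to $H(\{b\})\subseteq H_a$ and is less than
$b$. By \eqref{gap}, it is less than $a$. Let
$t(\alpha)=\ot(C_{r(\alpha)}\cap m(\alpha))$. Then $t(\alpha)<\ot(C_{r(\alpha)})$, so
$[t]<a$. Let $f(\rho,\zeta)$ be the $\zeta$th element of $C_\rho$ when this exists, and $0$
otherwise. Then $m(\alpha)=f(r(\alpha),t(\alpha))$ almost everywhere.

Suppose next that $\gamma(\alpha)\notin C_{r(\alpha)}$ almost everywhere. Let
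$t(\alpha)=\sup(C_{r(\alpha)}\cap\gamma(\alpha))$. Since $C_{r(\alpha)}$ is closed in
$r(\alpha)$ and $0<\gamma(\alpha)<r(\alpha)$, we have $t(\alpha)<\gamma(\alpha)$ almost
everywhere, so $[t]<a$. Let $f(\rho,\zeta)$ be the least element of $C_\rho$ above $\zeta$
when this exists, and $0$ otherwise. Again $m(\alpha)=f(r(\alpha),t(\alpha))$ almost
everywhere.
\end{proof}
This proves Theorem~\ref{main theorem}, and with it Theorem~\ref{Main}.
\end{proof}

\section{Measures have finitely many Rudin--Keisler predecessors}

In this section we assume $\AD^+$ and fix a measure $U$ on $\lambda$. Let
$a_0<\dots<a_{n-1}$ be its generators, and let $a_i=[g_i]$. For $I\subseteq n$, let
$g_I(\alpha)=(g_i(\alpha):i\in I)$. Theorem~\ref{RK} follows from a canonization theorem
for functions on $\lambda$.

\begin{theorem}\label{rk theorem}
For every function $f$ with domain $\lambda$ there are $I\subseteq n$ and $B\in U$ such
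that for all $\alpha,\beta\in B$,
\[
f(\alpha)=f(\beta)\iff g_I(\alpha)=g_I(\beta).
\]
Consequently $f_*U$ is isomorphic to $(g_I)_*U$. If $f_*U$ is a measure, then $I$ can be
chosen so that $\dim(f_*U)=|I|$, and if $I=n$ then $f_*U$ is isomorphic to $U$.
\end{theorem}
\begin{proof}
Replacing $f(\alpha)$ by the least $\alpha'$ such that $f(\alpha')=f(\alpha)$ changes
neither the partition induced by $f$ nor the isomorphism type of $f_*U$. We first treat
$f:\lambda\to\lambda$. Let $K=H(\{[f]\})$ and $I=\{i<n:a_i\in K\}$. By
Lemma~\ref{hull lemma}, $K=H(\{a_i:i\in I\})$. So there are functions $h,h'$ and a set
$B\in U$ on which $f=h\circ g_I$ and $g_I=h'\circ f$. This gives the displayed equivalence.
It also shows that $h$ is a bijection from $g_I[B]$ to $f[B]$ carrying $(g_I)_*U$ to
$f_*U$.

Let $W=f_*U$. The map $[k]_W\mapsto[k\circ f]_U$ is an order isomorphism from $\Lambda_W$
onto $K$, and it commutes with the operations used to form hulls. An element of $K\cap G_U$
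is not in the hull of the smaller elements of $K$, and by Lemma~\ref{hull lemma} every
other element of $K$ is. So $G_W$ is mapped onto $K\cap G_U$, and $\dim(W)=|I|$. If $I=n$,
then $K=H(G_U)=\Lambda_U$ by Lemma~\ref{hull lemma}. Then $[\id]\in K$, so $f$ is injective
on a set in $U$.

In particular, $\dim$ does not increase under projections. Two isomorphic measures,
regarded as ultrafilters on a common ordinal, are projections of each other, so they have
the same dimension. Hence the conclusions transfer to an arbitrary $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{normal form}]
Write $g=g_I$ for $I=n$, and let $W=g_*U$. Then $W$ concentrates on increasing
$n$-tuples. By Lemma~\ref{hull lemma}, $[\id]\in H(G_U)$, so $g$ is injective on a set in
$U$, and $W$ is isomorphic to $U$. If $f(s)<s(k)$ for $W$-almost all $s$, then
$[f\circ g]<a_k$. By Lemma~\ref{hull lemma}, $[f\circ g]\in H(\{a_0,\dots,a_{k-1}\})$,
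which says that $f$ is $W$-almost everywhere a function of $s\rest k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
In both parts we may take $\lambda$ larger than the ordinals considered.

For (1), let $I=\{i<n:a_i<j(\rho)\}$. We may assume that $g_i$ takes values in $\rho$ for
$i\in I$. Then $W=(g_I)_*U$ is an ultrafilter on $\rho^I$, which we transfer to $\rho$ by
an injection. The map $[k]_W\mapsto[k\circ g_I]_U$, for $k:\rho^I\to\rho$, is order
preserving and sends $j_W(\beta)$ to $j_U(\beta)$ for $\beta<\rho$. By
Lemma~\ref{hull lemma}, it maps $j_W(\rho)$ onto $j_U(\rho)$. So it is the identity.

For (2), suppose $\rho$ is regular and $a=\sup j[\rho]<j(\rho)$. We claim that $a$ is a
generator. Otherwise $a=j(f)(s)$ for some $f:\lambda^k\to\lambda$ and some $s$ whose
entries are below $j(\beta)$, where $\beta<\rho$. By regularity, $f[\beta^k]\cap\rho$ is
contained in some $\beta'<\rho$. Since $a<j(\rho)$, we get $a<j(\beta')$, which is absurd.
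Finally, the intervals $[\sup j[\rho],j(\rho))$ are pairwise disjoint, so distinct $\rho$
give distinct generators.
\end{proof}

\section{A perfect set theorem for $\lambda^\omega$}\label{psp section}

Call $A\subseteq\lambda^\omega$ \emph{separated} if for some $k<\omega$ the map
$x\mapsto x\rest k$ is injective on $A$. Separated sets are discrete, so the following
implies Theorem~\ref{PSP}.

\begin{theorem}\label{psp theorem}
Assume $\AD^+$. Let $\lambda<\Theta$ and $A\subseteq\lambda^\omega$. If $A$ is
wellorderable, then $A$ is a countable union of separated sets. If $A$ is not
wellorderable, then $A$ contains a homeomorphic copy of $2^\omega$.
\end{theorem}
\begin{proof}
Suppose $A$ is wellorderable and nonempty. It is a surjective image of $\bR$, so after
enlarging $\lambda$ we can write $A=\{x_\alpha:\alpha<\lambda\}$. Let $J$ consist of those
$B\subseteq\lambda$ such that $\{x_\alpha:\alpha\in B\}$ is a countable union of separated
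sets. By (D1), $J$ is closed under countable unions. Suppose $\lambda\notin J$. Then by
(D2) there is a measure $U$ on $\lambda$ which is disjoint from $J$.

Let $b_m=[\alpha\mapsto x_\alpha(m)]$ and $K_k=H(\{b_m:m<k\})$. Let $K=\bigcup_kK_k$, so
that $H(K)=K$. By Theorem~\ref{main theorem}, $K\cap G_U$ is finite, so it is contained in
some $K_k$. By Lemma~\ref{hull lemma}, $K=K_k$. Thus for each $m$ there are a function
$f_m$ and a set $B_m\in U$ such that $x_\alpha(m)=f_m(x_\alpha\rest k)$ for all
$\alpha\in B_m$. Let $B=\bigcap_mB_m$. Then $B\in U$, and $\{x_\alpha:\alpha\in B\}$ is
separated. So $B\in U\cap J$, a contradiction.

Suppose $A$ is not wellorderable. By (D5) there is an injection $F:2^\omega\to A$. Let
$Y_{m,\xi}=\{y:F(y)(m)=\xi\}$. For each $m$, only countably many of the disjoint sets
$Y_{m,\xi}$ are nonmeager, and by (D4) the union of the others is meager. By the Baire
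property, there is a dense $G_\delta$ set $Y$ such that every $Y\cap Y_{m,\xi}$ is open in
$Y$. So $F\rest Y$ is continuous. Let $Q\subseteq Y$ be homeomorphic to $2^\omega$. As $Q$
is compact and $F$ is injective, $F\rest Q$ is a homeomorphism onto its range.
\end{proof}

The two alternatives exclude each other, because a discrete subspace of $2^\omega$ is
countable.

\section{Towards an analysis of all measures}

Theorem~\ref{Main} counts the generators of a measure but does not identify them, so it is
not a substitute for description theory. In particular, Corollary~\ref{local} reduces the
measure bounding problem of \cite{JSS} for $\rho$ to measures on $\rho$, and says nothing
new about those. A natural next step would be to decide whether a measure can always be
built one generator at a time.

\begin{question}
Assume $\AD^+$. Let $U$ be normal in each coordinate, and let $W$ be its projection to the
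first $k$ coordinates. Is $U$ a $W$-sum of measures?
\end{question}

The proof of Theorem~\ref{main theorem} uses $\AD^+$, beyond $\AD+\DC_\bR$, only through
Theorem~\ref{sparse theorem}.

\begin{question}
Does $\AD+\DC_\bR$ imply that every ladder system on an ordinal below $\Theta$ is sparse?
\end{question}

\section{Theorem~\ref{RK} is optimal}\label{optimal}

We first show that the bound is attained in every dimension.

\begin{proposition}
Assume $\AD^+$. For each $n\geq1$ there is a measure of dimension $n$ with $2^n$ pairwise
nonisomorphic Rudin--Keisler predecessors.
\end{proposition}
\begin{proof}
Let $\kappa_0<\dots<\kappa_{n-1}$ be regular cardinals carrying normal,
$\kappa_i$-complete ultrafilters $\mu_i$, for instance the first $n$ projective ordinals
\cite{Jackson}. For $I\subseteq n$, let $U_I$ be the product of the $\mu_i$ for $i\in I$,
with the smallest cardinal quantified first. Let $U=U_n$, transferred to an ordinal, and
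let $a_0<\dots<a_{n-1}$ be the classes of the coordinate functions.

Suppose $f(s)<s(k)$ for $U$-almost all $s$. By the completeness of $\mu_i$ for $i>k$, $f$
is almost everywhere a function of $s\rest(k+1)$. By the normality of $\mu_k$, it is then
almost everywhere a function of $s\rest k$. So each $b\in\Lambda_U$ lies in
$H(\{a_i:a_i\leq b\})$, and therefore $\dim(U)\leq n$.

Each $U_I$ is a projection of $U$. If $i\in I$, then $U_I$ projects to a uniform
ultrafilter on $\kappa_i$. If $i\notin I$, then a function into $\kappa_i$ is $U_I$-almost
everywhere a function of the coordinates with index less than $i$, so it is almost
everywhere bounded. Hence the $U_I$ are pairwise nonisomorphic. By Theorem~\ref{RK},
$\dim(U)=n$.
\end{proof}

Next, it matters that the underlying set is wellorderable. The partition relation
$\omega_1\to(\omega_1)^\omega$ gives an ultrafilter on $[\omega_1]^\omega$ which projects
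to every finite power of the club filter. The $n$th power sends $\omega_1$ to
$\omega_{n+1}$ \cite{Jackson}, so these projections are pairwise nonisomorphic.

Finally, Theorem~\ref{RK} is not inherited from the corresponding statement in $\HOD$. We
include the following folklore argument for completeness.

\begin{proposition}[$\ZFC$]\label{zfc}
If $\kappa$ is $(\kappa+2)$-strong, then some $\kappa$-complete ultrafilter on $V_\kappa$
has infinitely many pairwise nonisomorphic Rudin--Keisler predecessors.
\end{proposition}
\begin{proof}
Let $j:V\to M$ have critical point $\kappa$, with $V_{\kappa+2}\subseteq M$. For
$m\leq\omega$, define recursively $s_m=(\kappa,(U_i:i<m))$ and
$U_m=\{X\subseteq V_\kappa:s_m\in j(X)\}$. This makes sense because $s_m$ is coded by an
element of $V_{\kappa+2}$, and so belongs to $j(V_\kappa)$. Each $U_m$ is a projection of
$U_\omega$. The factor map from $\mathrm{Ult}(V,U_m)$ to $M$ is the identity on
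$V_{\kappa+1}$ and has $U_i$ in its range for $i<m$. Hence $U_i\in\mathrm{Ult}(V,U_m)$ for
$i<m$. As $U_i\notin\mathrm{Ult}(V,U_i)$, the $U_i$ are pairwise nonisomorphic.
\end{proof}

Assume $\AD+V=L(\bR)$. Then $\Theta$ is a Woodin cardinal in $\HOD$ \cite{KW}, so
Proposition~\ref{zfc} applies in $\HOD$ to cofinally many $\kappa<\Theta$. Also
$\HOD\vDash\UA$, by a theorem of Woodin (see \cite{GS}). Thus Rudin--Keisler finiteness
holds in $L(\bR)$ below $\Theta$, while it fails below $\Theta$ in its $\HOD$, which is a
model of $\ZFC+\UA$.

\end{document}
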